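\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\fn}{\mathfrak n}
\newcommand{\so}{\mathfrak{so}(n,1)}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ep}{\operatorname{ep}}

\begin{document}
\title{Entropy production in Hilbert geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic flow of a properly convex projective $n$-manifold is completely dissipative unless the manifold is hyperbolic. In particular, it has no absolutely continuous invariant probability measure. Neither compactness nor strict convexity is assumed. If a non-hyperbolic manifold has finite volume, its volume entropy $h$ is less than $n-1$, and almost every orbit contracts phase volume at exponential rate at least $2(n-1-h)$. We also obtain a uniform result which involves no group: volume is contracted exponentially along almost every ray that spends a definite fraction of its time at points from which the domain does not look like an ellipsoid.
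\end{abstract}

\maketitle

\section{Introduction}

The dynamical system studied here is motion along straight lines in a bounded convex open set $\Omega\subset\R^n\subset\R P^n$, $n\ge2$. Speed is measured with the Hilbert norm
\[
F(x,y)=\frac12\left(\frac1{t_+}+\frac1{t_-}\right),
\qquad x\pm t_\pm y\in\partial\Omega,\quad t_\pm>0 .
\]
We call $\Omega$, or any projective image of it, a \emph{domain}. We write $d$ for the distance defined by $F$ and $B(x,t)$ for its closed balls. Let $\Gamma$ be a discrete group of projective automorphisms of $\Omega$. The quotient $M=\Omega/\Gamma$ is a \emph{properly convex projective manifold}. (If $\Gamma$ has torsion it is an orbifold, which makes no difference below.) Moving along lines at unit speed defines the geodesic flow $\phi$ on the bundle of directions $SM$. The manifold is hyperbolic when $\Omega$ is an ellipsoid.

The phase space has a natural volume. Let $I_x$ be the unit ball of $F(x,\cdot)$, let $|\cdot|$ denote Lebesgue measure, and let $\omega_n$ be the measure of the Euclidean unit ball. The Busemann volume is $\vol=\sigma\,dx$, where $\sigma(x)=\omega_n/|I_x|$. The normalized Lebesgue measure of $I_x$ projects to a probability measure on the directions at $x$. Integrating these measures against $\vol$ gives a projectively invariant measure $\mu$, which descends to $SM$. The Jacobian of the flow is the continuous function $J_t$ such that $\mu(\phi_tA)=\int_AJ_t\,d\mu$. Following D. Ruelle \cite{Ru}, we call
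\[
\ep(v):=\liminf_{t\to\infty}\Big(-\frac1t\log J_t(v)\Big)
\]
the \emph{entropy production} of the orbit of $v$.

For a hyperbolic manifold $\mu$ is the Liouville measure and $J_t\equiv1$. For other domains $F$ need not be twice differentiable, and the usual construction of an invariant volume is unavailable. Y. Benoist \cite{Be} showed that if $M$ is closed and $\Omega$ is strictly convex, then $\phi$ is Anosov, and has no absolutely continuous invariant probability measure unless $M$ is hyperbolic (see also \cite{Cr}). The ergodic theory of $\phi$ has since been developed for cusped manifolds \cite{CM} and for domains which are not strictly convex \cite{Br,Bl,BZ}, mainly with respect to Bowen--Margulis measures.

Does Benoist's alternative hold for every properly convex projective manifold? To our knowledge this has remained open. Our first result gives a positive answer in a strong form. We say that $\phi$ is \emph{completely dissipative} if, up to a $\mu$-null set, $SM$ is a disjoint union of sets $\phi_k(W)$, $k\in\mathbb Z$.

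\medskip
\noindent{\bf Theorem A.} {\it The geodesic flow of a properly convex projective manifold which is not hyperbolic is completely dissipative. In particular, it preserves no absolutely continuous probability measure.}
\medskip

Dissipativity says nothing about rates. To obtain one we need to measure how far $\Omega$ is from an ellipsoid when seen from a given point. Let $\cX$ be the space of pairs $(\Omega,x)$, with $\Omega\subset\R P^n$ a domain and $x\in\Omega$, in the Hausdorff topology. The group $G=PGL(n+1,\R)$ acts on $\cX$. We say that $\cK\subset\cX$ is \emph{non-round} if it is closed, $G$-invariant and contains no pointed ellipsoid.

For $v\in S\Omega$ let $x_t$ be the footpoint of $\phi_tv$. The volume entropy of $\Omega$ is
\[
h(\Omega):=\limsup_{t\to\infty}\frac1t\log\vol B(o,t).
\]

\medskip
\noindent{\bf Theorem B.} {\it Let $\cK$ be non-round and let $0<\beta<1$. There is $a=a(n,\cK,\beta)>0$ such that every domain $\Omega$ has the following properties.
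\begin{enumerate}
\item We have $\ep(v)\ge2a$ for almost every $v\in S\Omega$ such that the set $\{j\in\mathbb N:(\Omega,x_j)\in\cK\}$ has lower density greater than $\beta$.
\item If $(\Omega,x)\in\cK$ for all $x\in\Omega$, then $h(\Omega)\le n-1-a$.
\end{enumerate}}
\medskip

The bound $h\le n-1$ holds for all domains, by work of N. Tholozan \cite{Th} and of C. Vernicos and C. Walsh \cite{VW}. Equality does not characterize the ellipsoid, since it holds whenever $\partial\Omega$ is $C^{1,1}$ \cite{BBV}. Part (2) shows that some rigidity remains without a group: if $h(\Omega_i)\to n-1$, then suitable projective images of the $\Omega_i$ converge to an ellipsoid.

Part (1) applies to physical measures. A probability measure $\rho$ on $SM$ is \emph{physical} if it is the weak limit of the time averages along a set of orbits of positive $\mu$-measure. Its entropy production is $-\int\log J_1\,d\rho$.

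\medskip
\noindent{\bf Corollary.} {\it On a properly convex projective manifold which is not hyperbolic, every physical measure has positive entropy production.}
\medskip

Theorem B does not by itself cover manifolds of finite volume. Deep in a cusp the domain may look arbitrarily close to an ellipsoid, and we have no invariant volume to keep typical orbits from staying there. Our last result deals with this case.

\medskip
\noindent{\bf Theorem C.} {\it Let $M=\Omega/\Gamma$ be a properly convex projective manifold of finite volume which is not hyperbolic. Then $h(\Omega)<n-1$, and for almost every $v\in SM$,
\[
\ep(v)\ge2\big(n-1-h(\Omega)\big)>0 .
\]}

For closed strictly convex manifolds the inequality $h<n-1$ is due to M. Crampon \cite{Cr}. T. Barthelm\'e, L. Marquis and A. Zimmer \cite{BMZ} proved the corresponding inequality in finite volume for the critical exponent of $\Gamma$. That exponent is at most $h$. It equals $h$ when $M$ is closed, and also when $M$ is strictly convex of finite volume \cite{CM}. So in those two cases the first assertion of Theorem C is known. Our proof is independent of these results and uses no classification of the ends of $M$.

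\section{The Jacobian along a ray}

Unless we say otherwise, $c$ and $C$ denote positive constants depending only on $n$, and $\asymp$ means equality up to such factors.

\subsection{Pointed domains}
J.-P. Benz\'ecri \cite{Bz} proved that $G$ acts properly and cocompactly on $\cX$. Thus $\cX/G$ is compact and metrizable, and the pointed ellipsoids form a single point of it. Moreover, every pair $(\Omega,o)$ has a \emph{normal chart}. This is an affine chart in which $o=0$ and $\Omega$ lies between the Euclidean balls of radii $1$ and $R=R(n)$ about $0$.

Suppose $0\in\Omega$ and let $g(x)=\inf\{\lambda>0:x\in\lambda\Omega\}$. Integrating $F$ gives
\begin{equation}\label{dist}
e^{2d(0,x)}=\frac{1+g(-x)}{1-g(x)} .
\end{equation}
In particular $1-g(x)\ge e^{-2d(0,x)}$, so $\Omega-x\supset e^{-2d(0,x)}\Omega$. Since the origin was arbitrary,
\begin{equation}\label{lip}
F(x,\cdot)\le e^{2d(x,x')}F(x',\cdot)\qquad(x,x'\in\Omega).
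\end{equation}

In a normal chart $F(x,y)\ge|y|/2R$ everywhere, and $F(x,y)\le2|y|$ when $|x|\le1/2$. It follows that
\begin{equation}\label{small}
\vol B(o,1/2)\ge c .
\end{equation}
Let $x_t=x_t(\theta)$ be the unit speed ray from $o$ in the direction $\theta\in S^{n-1}$. The same bounds and \eqref{dist} give
\begin{equation}\label{ray}
1-g(x_t)\asymp e^{-2t},\qquad F(x_t,\theta)\asymp e^{2t},\qquad
|x_t|\asymp1\ \text{ for }t\ge1 .
\end{equation}

We will use two further facts. First, if $\cK$ is non-round, then so is its thickening
\[
\cK^{s}:=\{(\Omega,x):(\Omega,x')\in\cK\text{ for some }x'\in B(x,s)\}.
\]
Indeed, the triples $(\Omega,x,x')$ with $d(x,x')\le s$ form a compact set modulo $G$.

Second, suppose that $(\Omega_i,o_i)\to(\Omega,o)$ and that $Y_i\subset B(o_i,t)$ are Borel sets, with $t$ fixed. Let $Y$ be the set of subsequential limits of points $y_i\in Y_i$. By \eqref{dist}, the $Y_i$ eventually lie in a fixed compact subset of $\Omega$, on which the densities $\sigma_i$ converge uniformly to $\sigma$. They also eventually lie in any given neighbourhood of $Y$. Hence
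\begin{equation}\label{usc}
\limsup_i\vol_{\Omega_i}Y_i\le\vol_\Omega Y .
\end{equation}

\subsection{A formula for the Jacobian}
Identify $S\Omega$ with $\Omega\times S^{n-1}$. Since $n|I_x|=\int F(x,\theta)^{-n}\,d\theta$, we have
\[
d\mu=\frac1{n\omega_n}\,\sigma^2F^{-n}\,dx\,d\theta .
\]
On each line, $F$ times Euclidean length is the time parameter of the flow. So $\phi$ preserves the measure $F\,dx\,d\theta$, which however depends on the chart. Therefore
\begin{equation}\label{jac}
J_t(v)=\frac{w(\phi_tv)}{w(v)},\qquad
w(x,\theta):=\frac{\sigma(x)^2}{F(x,\theta)^{n+1}} .
\end{equation}
From \eqref{lip} we get
\begin{equation}\label{bound}
|\log J_t|\le(6n+2)|t| .
\end{equation}
In polar coordinates $(t,\theta)$ about $o=0$,
\begin{equation}\label{polar}
d\vol=\sigma\,|x_t|^{n-1}F^{-1}\,dt\,d\theta
=w^{1/2}F^{(n-1)/2}|x_t|^{n-1}\,dt\,d\theta .
\end{equation}

\subsection{Flat and elliptic rays}
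By Alexandrov's theorem \cite{Sc}, $\partial\Omega$ has a second order expansion at almost every point $\xi$. This means that in suitable Euclidean coordinates $(z,z_n)\in\R^{n-1}\times\R$ centred at $\xi$, the domain is given near $\xi$ by
\[
z_n>\psi(z),\qquad\psi(z)=q(z)+o(|z|^2),
\]
where $q$ is a nonnegative quadratic form. We call a ray ending at $\xi$ \emph{elliptic} if $q$ is positive definite, and \emph{flat} if $q$ is degenerate. Radial projection onto $\partial\Omega$ from an interior point is bi-Lipschitz. So almost every ray from any given point is flat or elliptic.

The next lemma is a classical rescaling argument; compare \cite{Bz,SM,BBV}.

\begin{Lemma}\label{dich}
Along a flat ray, $w(\phi_tv)\to0$. Along an elliptic ray, the class of $(\Omega,x_t)$ in $\cX/G$ converges to that of the ellipsoid.
\end{Lemma}

\begin{proof}
Let $s$ be the Euclidean distance from $x_t$ to $\xi$, and put $L_s(z,z_n)=(z/\sqrt s,z_n/s)$. As $t\to\infty$, the point $L_sx_t$ tends to $p=(0,b)$ for some $b>0$. Also $\psi(\sqrt s\,z)/s\to q(z)$ locally uniformly. So, within any bounded set, $L_s\Omega$ converges to $P=\{z_n>q(z)\}$. The Hilbert norm of $L_s\Omega$ at $L_sx_t$ therefore converges pointwise to the seminorm $F_P(p,\cdot)$, defined with the convention $1/\infty=0$.

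If $q$ is degenerate, this seminorm vanishes on a line, so $\{F_P(p,\cdot)<1\}$ has infinite measure. By Fatou's lemma,
\[
s^{-(n+1)/2}|I_{x_t}|=|L_sI_{x_t}|\to\infty .
\]
Since $F(x_t,\theta)\ge1/2s$, we obtain $w(\phi_tv)\le(2s)^{n+1}\sigma(x_t)^2\to0$.

If $q$ is positive definite, $P$ is projectively an ellipsoid. Suppose points of $L_s\Omega$ go to infinity with a limiting direction as $s\to0$. By convexity the ray from $p$ in that direction lies in $\overline P$, so the direction is vertical. Hence $(L_s\Omega,L_sx_t)\to(P,p)$ in $\cX$.
\end{proof}

\subsection{Proof of Theorem A}
Let $\mathcal C\subset SM$ be the conservative part in the Hopf decomposition of $\phi_1$ \cite[Chapter 1]{Aa}. We must show that $\mu(\mathcal C)=0$.

Almost every orbit in $\mathcal C$ returns infinitely often over some compact set $K\subset M$. The pairs $(\Omega,x)$ with $x$ over $K$ form a compact subset of $\cX/G$ which misses the ellipsoid. By Lemma \ref{dich}, the ray of such an orbit is not elliptic. Thus almost every $v\in\mathcal C$ has a flat ray, and $J_k(v)\to0$ by \eqref{jac}.

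On the other hand, Maharam's theorem \cite{Ma}, \cite[Section 3.4]{Aa} says that the Radon--Nikodym extension of a conservative invertible map is conservative. Here the extension is the map
\[
(v,s)\mapsto(\phi_1v,\,s/J_1(v))
\]
of $\mathcal C\times(0,\infty)$. Recurrence to $\mathcal C\times[1,2]$ shows that for almost every $v\in\mathcal C$ we have $J_k(v)\ge1/2$ infinitely often. Hence $\mu(\mathcal C)=0$.

An invariant probability measure gives zero mass to a wandering set and to all its iterates. So it cannot be absolutely continuous. \qed

\section{Positivity of entropy production}

Theorems B and C will follow from two estimates on the volume swept out by certain families of rays, Proposition \ref{count} and Theorem \ref{main}. These are proved in Section \ref{volume}, which does not depend on the present section.

Given a family $D$ of rays from $o$ and an integer $k\ge2$, we write
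\[
Z_k(D):=\{x_t(\theta):\theta\in D,\ k-1\le t\le k\}.
\]

\subsection{From volumes to Jacobians}

\begin{Lemma}\label{bc}
Let $D_k$ be Borel families of rays from $o$ such that
\[
\limsup_{k\to\infty}\frac1k\log\vol Z_k(D_k)\le n-1-a .
\]
Then $\ep\ge2a$ for almost every ray which belongs to $D_k$ for all large $k$. In particular, for every domain,
\begin{equation}\label{eph}
\ep\ge2\big(n-1-h(\Omega)\big)\quad\text{almost everywhere.}
\end{equation}
\end{Lemma}

\begin{proof}
In a normal chart $w(o,\theta)\asymp1$. By \eqref{ray} and \eqref{jac}--\eqref{polar},
\begin{equation}\label{half}
\int_DJ_k(o,\theta)^{1/2}\,d\theta\asymp e^{-(n-1)k}\vol Z_k(D).
\end{equation}
If $a'<a$, it follows that $\sum_ke^{a'k}\,\mathbf 1_{D_k}J_k^{1/2}$ is integrable, so its terms tend to zero almost everywhere. Together with \eqref{bound}, this proves the first claim. For the second, take $D_k=S^{n-1}$ and use Fubini's theorem.
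\end{proof}

\subsection{Proof of Theorem B}
Let $a$ be given by Theorem \ref{main}. A ray from $o$ whose visits to $\cK$ have lower density greater than $\beta$ belongs, for all large $k$, to the family $D_k(\cK,\beta)$ of that theorem. So (1) follows from Lemma \ref{bc}. Under the hypothesis of (2) these families contain every ray, and summing over $k$ gives $h(\Omega)\le n-1-a$. \qed

\medskip

We now deduce the Corollary. Let $\rho$ be physical, and choose a compact set $K\subset M$ such that the directions over its interior have $\rho$-measure greater than $1/2$. The $G$-orbits of the pairs $(\Omega,x)$ with $x$ over $K$ form a non-round set $\cK$.

Suppose the time averages of $v$ converge to $\rho$. Then the integers $j$ with $(\Omega,x_j)\in\cK^1$ have lower density greater than $1/2$. The function $\log J_1$ is bounded and continuous, and
\[
\int_0^t\log J_1(\phi_sv)\,ds=\log J_t(v)+O(1).
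\]
So $\ep(v)=-\int\log J_1\,d\rho$. This holds on a set of positive measure, and Theorem B shows that the common value is positive.

\subsection{The discreteness radius}
For the rest of this section $M$ has finite volume and $\Omega$ is not an ellipsoid. We will measure depth in the ends of $M$ by the size of the smallest element of $\Gamma$. The principle that a suitable conjugation enlarges all small elements at once is due to Kazhdan and Margulis \cite{KM}; see \cite{GLM} for its use as a drift function.

Given $(\Omega,x)\in\cX$, choose a convex cone $V\subset\R^{n+1}$ over $\Omega$ and a lift $\tilde x\in V$. The Hessian of Vinberg's characteristic function \cite{Vi},
\[
u\mapsto\int_{V^*}\langle p,u\rangle^2e^{-\langle p,\tilde x\rangle}\,dp ,
\]
is a positive definite quadratic form on $\R^{n+1}$. Up to a positive factor it is independent of the choices, continuous in $(\Omega,x)$ and equivariant. Let $\|\cdot\|_x$ be the associated operator norm on matrices. By Benz\'ecri's theorem there is $L=L(n)\ge1$ such that
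\begin{equation}\label{norms}
\|\cdot\|_y\le e^L\|\cdot\|_x\qquad\text{when }d(x,y)\le1 .
\end{equation}

Represent the elements of $\Gamma$ by the matrices of determinant $\pm1$ which preserve $V$, and set
\[
r(x):=\min_{\gamma\in\Gamma\setminus\{1\}}\|\gamma-1\|_x .
\]
This is a positive function on $M$.

\begin{Lemma}\label{rzero}
For each $\delta>0$, the set $\{r\ge\delta\}$ is relatively compact in $M$. In particular, $r$ is bounded.
\end{Lemma}

\begin{proof}
By Benz\'ecri's theorem, the elements with $d(x,\gamma x)\le2$ satisfy $\|\gamma^{\pm1}\|_x\le C$. If $r(x)\ge\delta$, they are $\delta/C$-separated, so their number is bounded in terms of $n$ and $\delta$. By \eqref{small}, the unit ball about $x$ in $M$ then has volume bounded below in terms of $n$ and $\delta$. There cannot be infinitely many disjoint balls of this kind, which proves the first claim. The second follows from \eqref{norms}.
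\end{proof}

Let $\mathbb B$ be the unit ball of $\R^n$. An element $X\in\so$ induces a vector field $\xi\mapsto X(\xi)$ on $\partial\mathbb B$. For a subalgebra $\fn\subset\so$, put
\[
N_\delta(\fn):=\{\xi\in\partial\mathbb B:|X(\xi)|\le\delta
\text{ for some }X\in\fn\text{ with }\|X\|_0=1\}.
\]

\begin{Lemma}\label{nil}
As $\delta\to0$, the measure of $N_\delta(\fn)$ tends to zero uniformly over all nilpotent subalgebras $\fn\subset\so$.
\end{Lemma}

\begin{proof}
We first show that $N_0(\fn)$ is null. Decompose $\mathbb C^{n+1}$ into the generalized weight spaces of $\fn$. A zero $\xi$ of $X\in\fn\setminus\{0\}$ is an eigenline of $X$.

Suppose the matrix $X$ is not nilpotent. Being traceless, it has two distinct eigenvalues, so $\xi$ lies in a proper sum of weight spaces. There are finitely many such sums, and each meets $\partial\mathbb B$ in a null set.

The nilpotent matrices in $\fn$ form a subalgebra $\mathfrak u$, the common kernel of the weights. Each nonzero element of $\mathfrak u$ is parabolic and has exactly one zero on $\partial\mathbb B$. If $\mathfrak u\ne0$, it has a nonzero central element, whose zero is fixed by all of $\mathfrak u$. So $\mathfrak u$ contributes at most one point to $N_0(\fn)$.

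Now suppose that $\delta_i\to0$ and $|N_{\delta_i}(\fn_i)|\ge\eta>0$. Nilpotent subalgebras form a closed subset of each Grassmannian, so we may assume that $\fn_i$ converges to a nilpotent subalgebra $\fn$. The points lying in infinitely many $N_{\delta_i}(\fn_i)$ form a set of measure at least $\eta$ contained in $N_0(\fn)$. This is a contradiction.
\end{proof}

The next lemma says that where $\Omega$ looks like an ellipsoid, $r$ grows exponentially in most directions.

\begin{Lemma}\label{thin}
For every $\varepsilon>0$ there are an integer $T\ge12L$ and a non-round set $\cK$ with the following property. If $(\Omega,x)\notin\cK$, then the set
\[
S(x):=\{y\in B(x,T+3):r(y)\le e^{T/2}r(x)\}
\]
has volume at most $\varepsilon e^{(n-1)T}$.
\end{Lemma}

\begin{proof}
We begin with a calculation in $\mathbb B$. Let $y=b_t0$, where $b_t$ is the hyperbolic translation of length $t$ towards $\xi$ along the line through $0$. Then $\|X\|_y=\|b_{-t}Xb_t\|_0$ for $X\in\so$. Conjugation by $b_{-t}$ has eigenvalues among $e^{-t},1,e^t$, and the first two eigenspaces together form the stabilizer of $\xi$. Hence
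\[
\|X\|_y\ge c\,e^t|X(\xi)| .
\]
For a nilpotent subalgebra $\fn\subset\so$, let
\[
S_\fn:=\{y\in B(0,T+3):\|X\|_y\le e^{T/2}
\text{ for some }X\in\fn\text{ with }\|X\|_0=1\}.
\]
A point of $S_\fn$ either has its direction in $N_\delta(\fn)$, or lies within distance $T/2+\log(1/c\delta)$ of $0$. Thus
\[
\vol S_\fn\le C|N_\delta(\fn)|\,e^{(n-1)T}+C\delta^{1-n}e^{(n-1)T/2}.
\]
Using Lemma \ref{nil}, choose first $\delta$ and then $T\ge12L$ so that
\begin{equation}\label{model}
\vol S_\fn<\varepsilon e^{(n-1)T}\quad\text{for every nilpotent }\fn .
\end{equation}

Suppose that no $\cK$ works for this $T$. Then there are points $x_i$ with $\vol S(x_i)>\varepsilon e^{(n-1)T}$ such that the class of $(\Omega,x_i)$ tends to that of the ellipsoid. As $\Omega$ is not an ellipsoid, the $x_i$ leave every compact subset of $M$, and $r(x_i)\to0$ by Lemma \ref{rzero}. After applying projective maps we have $(\Omega_i,x_i)\to(\mathbb B,0)$, with conjugates $\Gamma_i$ of $\Gamma$ acting on $\Omega_i$.

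By the theorem of Zassenhaus and Kazhdan--Margulis \cite[Theorem 8.16]{Ra}, $SL(n+1,\R)$ has a neighbourhood $U$ of the identity whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. In a suitable complex basis, such a subgroup consists of block diagonal matrices in which each block is a scalar plus a strictly upper triangular matrix. The real matrices having this form in that basis make up a nilpotent Lie algebra. So there are nilpotent subalgebras $\fn_i\subset\mathfrak{gl}(n+1,\R)$ which contain $\gamma-1$ for every $\gamma\in\Gamma_i\cap U$. Pass to a subsequence with $\fn_i\to\fn_\infty$, and put $\fn=\fn_\infty\cap\so$.

Let $y$ be a subsequential limit of points $y_i\in S(x_i)$. Choose $\gamma_i\in\Gamma_i$ realizing $r(y_i)$, and write $\gamma_i=1+s_iX_i$ with $s_i>0$ and $\|X_i\|_{x_i}=1$. Then
\[
r(x_i)\le s_i\le e^{L(T+3)+T/2}\,r(x_i),\qquad\|X_i\|_{y_i}\le e^{T/2}.
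\]
In particular $s_i\to0$, and a subsequence of the $X_i$ converges to some $X\in\fn_\infty$. For each real $t$, the powers $\gamma_i^{\lfloor t/s_i\rfloor}$ converge to $\exp tX$. So $\exp tX$ preserves $\mathbb B$ and has determinant one, and hence $X\in\fn$.

We have shown that $y\in S_\fn$. Now \eqref{usc} gives $\vol S_\fn\ge\varepsilon e^{(n-1)T}$, contradicting \eqref{model}.
\end{proof}

\subsection{Proof of Theorem C}
By \eqref{eph}, it suffices to prove that $h(\Omega)<n-1$. Put $\beta=1/(12L)$ and take $\varepsilon=\varepsilon(n,\beta)$ from Proposition \ref{count}. Then take $T$ and $\cK$ from Lemma \ref{thin}. We apply Proposition \ref{count} with $Y(x)=S(x)$ if $(\Omega,x)\notin\cK$, and $Y(x)=\emptyset$ otherwise.

Fix $o$. For a ray $(x_t)$ from $o$, set
\[
u_j:=\log r(x_{j+T})-\log r(x_j).
\]
By \eqref{norms} we have $u_j\ge-LT$. The sum $\sum_{j<k}u_j$ telescopes and $r$ is bounded, so this sum is at most a constant $A$ independent of $k$ and of the ray. If $m$ of the indices $j<k$ satisfy $u_j\le T/4$, then
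\[
(k-m)T/4-mLT\le A .
\]
Hence $m\ge2\beta k$ for all large $k$, uniformly in the ray.

Suppose that $u_j\le T/4$ and $(\Omega,x_j)\notin\cK^1$. Let $x\in B(x_j,1)$ and $y\in B(x_{j+T},2)$. Then $(\Omega,x)\notin\cK$, $d(x,y)\le T+3$, and
\[
r(y)\le e^{3L+T/4}\,r(x)\le e^{T/2}r(x).
\]
So $j$ is rare in the sense of Proposition \ref{count}.

Consequently, for large $k$, every ray from $o$ either has at least $\beta k$ rare indices below $k$, or belongs to $D_k(\cK^1,\beta)$. Proposition \ref{count} and Theorem \ref{main} then give
\[
\limsup_{k\to\infty}\frac1k\log\vol Z_k(S^{n-1})<n-1,
\]
and therefore $h(\Omega)<n-1$. \qed

\section{An integral inequality and volume estimates for families of rays}
\label{volume}

\subsection{The square of the volume density}
We bound $\sigma^2$ by the Jacobian of a gradient map. The potential is the logarithm of Vinberg's characteristic function \cite{Vi}. Integrating the Hessian determinant of such a logarithmic transform is a device used by B. Klartag in \cite{Kl}. Below, $\Omega^\circ$ is the polar body of $\Omega$.

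\begin{Lemma}\label{L2}
If $0\in\Omega$ and $0<s<1$, then
\[
\int_{(1-s)\Omega}\sigma^2\,dx\le Cs^{-n}|\Omega^\circ| .
\]
\end{Lemma}

\begin{proof}
Let $P_x=(\Omega-x)^\circ$ and $f(x)=|P_x|$. The map $p\mapsto p/(1-\langle p,y\rangle)$ takes $P_x$ onto $P_{x+y}$. Computing its Jacobian gives
\[
f(x+y)=\int_{P_x}(1-\langle p,y\rangle)^{-n-1}\,dp .
\]
Writing $\mathbb E$ for the average over $p\in P_x$, we obtain $\nabla\log f(x)=(n+1)\,\mathbb Ep$ and
\begin{align*}
D^2\log f(x)(y,y)
&=(n+1)(n+2)\,\mathbb E\langle p,y\rangle^2-(n+1)^2\big(\mathbb E\langle p,y\rangle\big)^2\\
&\ge\mathbb E\langle p,y\rangle^2 .
\end{align*}

Let $m$ be the maximum of $|\langle p,y\rangle|$ on $P_x$, attained at $p_0$. The support function of $P_x$ at $\pm y$ is $1/t_\pm$, so $m\ge F(x,y)$. On the subset $\frac34p_0+\frac14P_x$ of $P_x$ we have $|\langle p,y\rangle|\ge m/2$. Thus
\[
D^2\log f(x)(y,y)\ge4^{-n-1}F(x,y)^2 .
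\]
Comparing the volumes of unit balls gives $\sigma^2\le C\det D^2\log f$.

The function $\log f$ is strictly convex, so its gradient is injective. If $x\in(1-s)\Omega$, then $\Omega-x\supset s\Omega$, and so\[
\nabla\log f(x)\in(n+1)P_x\subset(n+1)s^{-1}\Omega^\circ .
\]
The lemma follows by changing variables.
\end{proof}

\begin{Lemma}\label{cone}
In a normal chart for $(\Omega,o)$, let $\widehat D$ be the cone over a Borel set $D\subset S^{n-1}$. Then
\[
\vol\big(B(o,t)\cap\widehat D\big)\le C|D|^{1/2}e^{(n-1)t}.
\]
\end{Lemma}

\begin{proof}
Let $A_k=\{x:k\le d(o,x)<k+1\}$. By \eqref{dist}, $A_k\subset(1-e^{-2k-2})\Omega$, so Lemma \ref{L2} gives $\int_{A_k}\sigma^2\,dx\le Ce^{2nk}$. By \eqref{ray}, $|A_k\cap\widehat D|\le Ce^{-2k}|D|$. The Cauchy--Schwarz inequality now yields
\[
\vol(A_k\cap\widehat D)\le C|D|^{1/2}e^{(n-1)k},
\]
and we sum over $0\le k\le t$.
\end{proof}

The case $D=S^{n-1}$ recovers the known bound $h\le n-1$ of \cite{Th,VW}. What we need in addition is the factor $|D|^{1/2}$. It allows us to integrate the pointwise limits of Lemma \ref{dich}, a step which in \cite{BBV} is carried out for $C^{1,1}$ boundaries and in dimension two.

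\begin{Lemma}\label{negl}
If $\cK$ is non-round, then for every $(\Omega,o)\in\cX$,
\[
\lim_{t\to\infty}e^{-(n-1)t}\vol\{y\in B(o,t):(\Omega,y)\in\cK\}=0 .
\]
\end{Lemma}

\begin{proof}
Work in a normal chart. By \eqref{polar}, the quantity in the statement is $\int f_t(\theta)\,d\theta$, where
\[
f_t(\theta)=e^{-(n-1)t}\int_0^t\mathbf 1_\cK(\Omega,x_\tau)\,
w^{1/2}F^{(n-1)/2}|x_\tau|^{n-1}\,d\tau .
\]
We use Lemma \ref{dich}. On a flat ray the integrand is $o(e^{(n-1)\tau})$, by \eqref{ray}. On an elliptic ray it vanishes for large $\tau$. So $f_t\to0$ almost everywhere. By Lemma \ref{cone}, $\int_Df_t\le C|D|^{1/2}$ for every $D$. The family $f_t$ is thus uniformly integrable, and Vitali's theorem applies.
\end{proof}

\subsection{Rays which often make rare choices}
The following estimate is the usual exponential bound for paths in a branching process. Its point is that $\varepsilon$ does not depend on the step length $T$.

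\begin{Proposition}\label{count}
For each $0<\beta<1$ there is $\varepsilon=\varepsilon(n,\beta)>0$ with the following property. Let $(\Omega,o)\in\cX$, let $T\ge1$ be an integer, and assign to each $x\in\Omega$ a Borel set $Y(x)\subset\Omega$ with
\[
\vol Y(x)\le\varepsilon e^{(n-1)T}.
\]
Call an integer $j\ge0$ \emph{rare} for a ray $(x_t)$ if
\[
B(x_{j+T},2)\subset Y(x)\quad\text{for all }x\in B(x_j,1).
\]
Let $R_k$ be the family of rays from $o$ with at least $\beta k$ rare indices in $[0,k)$. Then $Z_k(R_k)$ is contained in a Borel set of volume at most
\[
C_T\,e^{(n-1-1/T)k},
\]
where $C_T$ depends only on $n$ and $T$.
\end{Proposition}

\begin{proof}
By Lemma \ref{cone} we may assume $k\ge T$. Let $\mathcal N\subset\Omega$ be a maximal set with mutual distances greater than one. The balls of radius $1/2$ about its points are disjoint. So by \eqref{small} and Lemma \ref{cone} there is $C_1=C_1(n)\ge1$ such that, for every $x\in\Omega$,
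\begin{align*}
\#\{y\in\mathcal N:d(x,y)\le T+2\}&\le C_1e^{(n-1)T},\\
\#\{y\in\mathcal N:B(y,1/2)\subset Y(x)\}&\le C_1\varepsilon e^{(n-1)T}.
\end{align*}
Define $\varepsilon<1$ by $2C_1\varepsilon^{\beta/2}=e^{-1}$, and put $m=\lfloor k/T\rfloor+1$. Note that $m\le2k/T$.

Take a ray in $R_k$. For some $b\in\{0,\dots,T-1\}$, at least $\beta k/T\ge\beta m/2$ of its rare indices below $k$ are congruent to $b$ modulo $T$. For $0\le i\le m$, choose $y_i\in\mathcal N\cap B(x_{b+iT},1)$. Then
\[
d(o,y_0)\le T,\qquad d(y_i,y_{i+1})\le T+2,
\]
and $B(y_{i+1},1/2)\subset Y(y_i)$ for at least $\beta m/2$ values of $i<m$.

There are at most $2^m$ choices for this set of values. So the number of possible chains $(y_0,\dots,y_m)$ is at most
\[
C_1e^{(n-1)T}\,2^m\big(C_1e^{(n-1)T}\big)^m\varepsilon^{\beta m/2}
=C_1e^{(n-1)T(m+1)-m}.
\]
Since $k<mT\le k+T$, this is at most $C_1e^{2(n-1)T}e^{(n-1-1/T)k}$. Finally, the points $x_t$ with $k-1\le t\le k$ lie in $B(y_m,2T+1)$, whose volume is bounded in terms of $n$ and $T$.
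\end{proof}

\subsection{The uniform estimate}
The convergence in Lemma \ref{negl} need not be uniform in $(\Omega,o)$, since a domain can look round down to an arbitrarily small scale. We get around this by applying Proposition \ref{count} for many values of $T$ at once.

\begin{Theorem}\label{main}
Let $\cK$ be non-round and $0<\beta<1$. For $(\Omega,o)\in\cX$, let $D_k(\cK,\beta)$ be the family of rays from $o$ such that $(\Omega,x_j)\in\cK$ for at least $\beta k$ integers $j\in[0,k)$. There are $a>0$ and $k_0$, depending only on $n$, $\cK$ and $\beta$, such that
\[
\vol Z_k\big(D_k(\cK,\beta)\big)\le e^{(n-1-a)k}\qquad(k\ge k_0).
\]
\end{Theorem}

\begin{proof}
Let $\varepsilon=\varepsilon(n,\beta/2)$, and put
\[
Q(\Omega,x,t):=\{y\in B(x,t):(\Omega,y)\in\cK^2\}.
\]
For each integer $T\ge1$, let $H_T\subset\cX/G$ consist of the pairs with
\[
\vol Q(\Omega,x,T+4)\ge\varepsilon e^{(n-1)T}.
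\]
By \eqref{usc}, $H_T$ is closed. By Lemma \ref{negl}, each point of $\cX/G$ lies in only finitely many of the $H_T$.

For a given $\Omega$ and $T$, let $Y(x)=Q(\Omega,x,T+3)$ if this set has volume at most $\varepsilon e^{(n-1)T}$, and let $Y(x)=\emptyset$ otherwise. Call the corresponding rare indices \emph{$T$-rare}. The triangle inequality shows that
\begin{equation}\label{crit}
(\Omega,x_j)\notin H_T\ \text{ and }\ (\Omega,x_{j+T})\in\cK
\quad\Longrightarrow\quad j\text{ is $T$-rare}.
\end{equation}

Suppose the theorem is false. Then there are pairs $(\Omega_i,o_i)$ and integers $k_i\ge i$ for which the volume in the statement exceeds $e^{(n-1-1/i)k_i}$. Fix an integer $l\ge1$. For large $i$ we have $k_i\ge l^2$ and
\[
\sum_{T=1}^lC_T\,e^{(n-1-1/T)k_i}<e^{(n-1-1/i)k_i}.
\]
Choose such an $i$. By Proposition \ref{count}, some ray in $D_{k_i}(\cK,\beta)$ has fewer than $\beta k_i/2$ $T$-rare indices in $[0,k_i)$, simultaneously for all $T\le l$.

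Let $\pi_l$ be the average of the Dirac masses at the classes of $(\Omega_i,x_j)$, $0\le j<k_i$, along this ray. At least $\beta k_i-T$ of these indices satisfy $(\Omega_i,x_{j+T})\in\cK$. So \eqref{crit} gives
\[
\pi_l(H_T)\ge\frac\beta2-\frac1l\qquad(T\le l).
\]
Since $\cX/G$ is compact, a subsequence of the $\pi_l$ converges weakly to a probability measure $\pi$. Since $H_T$ is closed, $\pi(H_T)\ge\beta/2$ for every $T$. But $\mathbf 1_{H_T}\to0$ pointwise, so $\pi(H_T)\to0$. This contradiction proves the theorem.
\end{proof}

\section{Concluding remarks and questions}

The factor $2$ in \eqref{eph} cannot be improved. The Hilbert geometry of a simplex is a normed space, so $h=0$. Almost every ray ends in the interior of a facet. At Euclidean distance $s$ from such an endpoint, both $\sigma$ and $F$ are of order $1/s$, and \eqref{jac} gives $\ep=2(n-1)$.

The square root in \eqref{half} has a dynamical meaning. The flip $\iota(x,\theta)=(x,-\theta)$ preserves $\mu$, and $J_t(\iota\phi_tv)=1/J_t(v)$. Hence, for $M$ of finite volume and every real $s$,
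\[
\int_{SM}J_t^{\,s}\,d\mu=\int_{SM}J_t^{\,1-s}\,d\mu .
\]
This is the fluctuation symmetry of reversible systems \cite{ES,GC}. Formula \eqref{half} says that the exponent at the centre of symmetry $s=1/2$, computed on the rays from one point, is exactly $h-(n-1)$.

We end with two questions. Theorem C gives contraction along almost every orbit, but does not say how these orbits are distributed.

\medskip
{\it Let $M$ be a non-compact properly convex projective manifold of finite volume. When does almost every orbit spend a positive fraction of its time in a compact set?}
\medskip

The constant $a$ in Theorem B comes from a compactness argument, so we have no estimate for it.

\medskip
{\it Is $\ep(v)$ bounded below, for almost every $v$, by a dimensional constant times the lower time average of the squared Banach--Mazur distance (in logarithmic form) from $I_{x_t}$ to the Euclidean ball?}
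\medskip

\end{document}
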